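\documentclass[a4paper,12pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defin}[equation]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Pp}{\mathcal P}
\newcommand{\B}{\mathcal B}
\newcommand{\Ren}{\mathcal R}
\newcommand{\Err}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}

\title{\LARGE\textbf{Wandering Fatou Components:\\ Parabolic Renormalization and Hausdorff Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The space of complex H\'enon maps of degree $d\geq2$ has real dimension $2d$. The maps with a wandering Fatou component form a subset of Hausdorff dimension at least $2d-\frac32$. This solves a problem of Berger and Biebler.

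The phenomenon is already present in one-parameter families. The parameters with a wandering Fatou component have dimension at least $\frac12$ in the quadratic H\'enon family with any small fixed Jacobian, and near every bifurcation of a moderately dissipative family.

The proof uses an infinite sequence of near-parabolic renormalizations. A sparse set of the return times directs an open set through infinitely many folds. The other return times remain free and carry the dimension.
\end{abstract}

\section{Introduction}
This paper is concerned with the size of the set of polynomial automorphisms of $\C^2$ which have a wandering Fatou component. The Fatou set of a holomorphic map is the open set on which its iterates form a normal family. A connected component of this set is \emph{wandering} if it is never mapped to a periodic component. Given a family of maps, one first asks whether wandering components occur at all. If they do, one would like to know how many parameters have them. We measure this by Hausdorff dimension.

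For rational maps in one variable there is nothing to measure: by Sullivan's theorem \cite{Su}, wandering components do not exist.

In two variables they do. The first examples were polynomial skew products, obtained by parabolic implosion in \cite{ABDPR}. For polynomial automorphisms they were found by Berger and Biebler \cite{BB}, among real H\'enon maps of degree $6$, and the same method applies in degree $5$. Their construction develops a mechanism of Colli and Vargas \cite{CV}, see also \cite{KS}. It needs five parameters, which unfold five homoclinic tangencies independently.

How large is the set of such maps? Berger and Biebler posed the problem of finding an explicit lower bound for its Hausdorff dimension in degree $5$. They also asked whether it is nonempty in degree at most $4$. We give a bound in every degree. Let $\mathcal H_d$ be the space of H\'enon maps
$$
(x,y)\mapsto(P(x)-by,\,x),\qquad b\in\C^*,
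$$
where $P$ is a monic centered polynomial of degree $d$. It has real dimension $2d$. Our main results are the following.

\paragraph{Theorem A.}
\begin{itemize}
\item For every $d\geq2$, the maps in $\mathcal H_d$ with a wandering Fatou component form a set of Hausdorff dimension at least $2d-\frac32$.
\item There is $b_0>0$ such that, for every $b\in\C$ with $0<|b|<b_0$, the parameters $c\in\C$ for which $(x,y)\mapsto(x^2+c-by,x)$ has a wandering Fatou component form a set of Hausdorff dimension at least $\frac12$.
\end{itemize}

Theorem A is deduced from Theorem \ref{theo:local} in Subsection \ref{sub:AB}.

\bigskip

In degree $5$ the bound is $17/2$, in a space of dimension $10$. The result can be compared with the one of Berger and De Simoi \cite{BDS}: in a generic real unfolding of a dissipative homoclinic tangency, the parameters with infinitely many sinks have dimension at least $\frac12$. Coexisting sinks can be created one after the other, each at a scale as small as one wishes. A wandering domain leaves no such freedom, because a single open set has to survive all steps of the construction.

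As in \cite{CV,BB}, this open set passes through infinitely many folds. Each passage squares its size, provided the critical value of one fold falls almost exactly on the critical point of the next. We have to meet infinitely many conditions of this kind with one parameter.

To do so we renormalize infinitely often, always near a parabolic point. Each renormalization is labelled by an integer $k$, its \emph{digit}, which is the time spent near the parabolic point. It magnifies the parameter by a factor of order $k^2$, but the phase space only by a bounded factor. The latter factor has an expansion in $1/k$ with a nonzero first order term. Hence a few digits can solve one of the conditions with very high precision, much as a number is approximated by a short sum of unit fractions. The other digits only need to be large. They produce dimension $\frac12$, for the same reason as in Good's theorem on continued fractions with growing digits \cite{Go}.

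The second dimension supplies the folds. Two orbits which reach the critical point with different pasts have different critical values, at a distance governed by the Jacobian. In one variable these values coincide, and the construction breaks down, as it must.

Several ingredients come from earlier work. The passage near a parabolic point is the theory of Douady and Lavaurs \cite{La,Sh}; we prove the first order expansion that we need. Renormalization through such a passage, and towers of these, appear in \cite{DBDS,Ep,Hi}. Renormalization of H\'enon-like maps was developed in \cite{CLM,Ha}. For real period doubling combinatorics and small Jacobian there are no wandering domains, see \cite{Ou}. The suggestion to combine parabolic techniques with chains of folds was made in \cite{BB}.

\bigskip

The construction applies to every strongly dissipative H\'enon-like family close to the quadratic family. Such families appear near homoclinic tangencies, and so the estimate holds throughout the bifurcation locus of Dujardin and Lyubich \cite{DL}.

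\paragraph{Theorem B.}
Let $(f_\lambda)_{\lambda\in\mathcal M}$ be a holomorphic family of polynomial automorphisms of $\C^2$ of dynamical degree $d\geq2$, with $|\mathrm{Jac}\,f_\lambda|<d^{-2}$ and $\dim_\C\mathcal M=n$. In every open set which meets the bifurcation locus, the parameters with a wandering Fatou component form a set of Hausdorff dimension at least $2n-\frac32$.

\bigskip

Theorem B is also proved in Subsection \ref{sub:AB}.

\bigskip

Our parameters are complex, and nothing is claimed for real maps. We do not know whether the bounds are optimal. Since each passage through a fold seems to exclude most parameters, we expect at least the following.

\paragraph{Conjecture.}
For fixed $b$ with $0<|b|<1$, the parameters $c$ for which $(x,y)\mapsto(x^2+c-by,x)$ has a wandering Fatou component form a set of Hausdorff dimension smaller than $2$.

\newpage
\tableofcontents

\section{Preliminaries}
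In this section we define the families to be renormalized, and we describe the passage of an orbit near a parabolic point.

\subsection{H\'enon-like families}
Let $\D(a,r)$ be the disc of center $a$ and radius $r$. If $U$ is a disc or a ball, $sU$ is the concentric one with radius multiplied by $s$. Put
$$
\D=\D(0,100),\quad \D'=\D(0,2\cdot10^4),\quad \Delta=\D(\tfrac12,\tfrac1{10}),\quad V=\D(\tfrac12,\tfrac35),
$$
and $S=\exp\big([1,\frac92]+i[-1,1]\big)\subset\D$. Note that $V$ contains $0$ and $2\Delta$.

Let $q(x)=x^2-\frac34$. The fixed point $-\frac12$ has multiplier $-1$, and $q^2(x)-x=(x+\frac12)^3(x-\frac32)$. The orbit of the critical value stays in $[-\frac34,-\frac3{16}]$ and converges to $-\frac12$. The point $\frac12$ is in the Julia set $J(q)$.

\begin{lem}\label{lem:branch}
Let $K\subset\C\setminus(-\infty,-\frac3{16}]$ be compact and let $U$ be an open set which meets $J(q)$. Some inverse branch of an iterate of $q$, defined near $K$, maps $K$ into $U$.
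\end{lem}
\begin{proof}
The iterates of the principal branch of $\sqrt{x+3/4}$ converge to $\frac32$ uniformly on $K$. The iterated preimages of $\frac32$ are dense in $J(q)$, which contains no critical point.
\end{proof}

Fix such a branch from $S$ into $\frac18\Delta$. Choose $\Pp=\D(-\frac34,r_0)$, $r_0<\frac1{100}$, so small that this branch persists, with values in $\frac14\Delta$, for all maps within $2r_0$ of $q$ on $\D$.

A \emph{one-dimensional family} is a bounded holomorphic function $g(c,x)=g_c(x)$ on $\Pp\times\D$, close in the supremum norm to $Q(c,x)=x^2+c$. We denote the critical point of $g_c$ near $0$ by $x_*=x_*(c)$ and its critical value by $\nu=\nu(c)$. The parameter near $-\frac34$ at which the fixed point has multiplier $-1$ is denoted by $c_*=c_*(g)$.

\begin{defin}
A \emph{H\'enon-like family} is a holomorphic function $F(c,x,y)$ on $\Pp\times\D^2$ which is injective in $y$. It defines the injective maps $f_c(x,y)=(F(c,x,y),x)$. It has \emph{dissipation $\beta$ with tolerance $\vartheta$} if
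$$
\big|\log|\partial_yF|+\beta\big|\leq\vartheta\beta .
$$
Its \emph{one-dimensional part} is $g=F(\cdot,\cdot,0)$.
\end{defin}

The multipliers of the two cycles of period three of $x^2+c$ are the roots of
$$
\mu^2-(8c+16)\mu+64(c^3+2c^2+c+1)=0.
$$
At $c=-\frac34$ they are $\mu=5+6\tau i$, with $\tau=\pm1$, and $d\mu/dc=4-5\tau i$. We call $\tau$ the \emph{type}. We will need the two numbers
\begin{equation}\label{eq:kappa}
\kappa_\tau=2\tau\pi i\,\frac1\mu\frac{d\mu}{dc}=\frac{2\pi}{61}\,(49-10\tau i).
\end{equation}

\subsection{The parabolic passage}
The next proposition gives the parameters at which the critical value leaves the parabolic point after $k$ steps and lands on a prescribed point $z_0$.

\begin{prop}\label{prop:gate}
Fix a type $\tau$. There are a disc $Z$, centered at an iterated $q$-preimage of the cycle of type $\tau$, and integers $n_0,C_0$ with the following property. For $g$ near $Q$ and large even $k$ there are holomorphic functions $\gamma_k:Z\to\Pp$ and $\Gamma_k:Z^2\to\C^*$, depending holomorphically on $g$, such that:
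\begin{itemize}
\item[(i)] For $c=\gamma_k(z_0)$, the map $z\mapsto\nu(c)+(z-z_0)\Gamma_k(z_0,z)$ is an inverse branch of $g_c^{n_0+k}$ on $Z$. The corresponding orbits lie in $\{\frac1{10}<|x|<1\}$, and their last $k$ points lie within $\frac1{100}$ of $-\frac12$.
\item[(ii)] Uniformly in all variables,
$$
\gamma_k=c_*(g)+k^{-1}\dot\gamma+O(k^{-2}),\qquad \Gamma_k=\Gamma_\infty+k^{-1}\dot\Gamma+O(k^{-2}).
$$
The coefficients and $\log\Gamma_\infty$ are bounded and holomorphic. The number $\dot\gamma$ depends only on $g$, and equals $\tau\pi i$ for $g=Q$.
\item[(iii)] $|\gamma_k(z_0)-\gamma_k(z_0')|\geq|z_0-z_0'|/(C_0k^2)$. If $k+C_0\leq k'\leq2k$, then $\gamma_k(Z)$ and $\gamma_{k'}(Z)$ are at distance at least $1/(C_0k^2)$.
\end{itemize}
\end{prop}

\begin{proof}
Write the multiplier of the fixed point near $-\frac12$ as $-e^{\epsilon/2}$, and use $\epsilon$ as parameter. For $Q$ we have $\epsilon=-2(c+\frac34)+O((c+\frac34)^2)$. All the changes of variable below are holomorphic in $(g,\epsilon)$.

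\smallskip
\noindent\textbf{Step 1: an approximate Fatou coordinate.}
The even terms of $g_c$ at the fixed point are not resonant. So there is a local coordinate in which its Taylor polynomial of degree $11$ is odd. The square $u$ of this coordinate satisfies $u\circ g_c=J(u)+O(u^6)$, where $J(u)=e^\epsilon u+j_2u^2+\cdots$ is a polynomial. Here $j_2\neq0$, because $-\frac12$ is a triple root of $q^2(x)-x$.

The exponential map of the group of $5$-jets is locally invertible at every nilpotent element. Hence $J$ agrees up to $O(u^6)$ with the time-one map of a vector field $u(\epsilon+ua(u))\partial_u$, with $a(0)\neq0$. After replacing $u$ by $ua(u)$, the time form of this field is
$$
\frac{1+ur(u)}{u(u+\epsilon)}\,du=d\Phi,\qquad \Phi=\zeta+r(-\epsilon)\log(u+\epsilon)+s(u).
$$
Here $r$ and $s$ are holomorphic, and $\zeta$ is defined by
\begin{equation}\label{eq:zeta}
-\frac1u=\frac{1-e^{-\epsilon\zeta}}{\epsilon},\qquad\text{that is,}\qquad u+\epsilon=ue^{-\epsilon\zeta}.
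\end{equation}
If $|\epsilon\zeta|\leq4$, then $|u+\epsilon|\asymp|u|\asymp|\zeta|^{-1}$. If moreover $|\zeta|\geq W$, a large constant, it follows that
\begin{equation}\label{eq:abel}
\zeta\circ g_c^{\pm1}=\zeta\pm1+O(\zeta^{-1}),\qquad \Phi\circ g_c^{\pm1}=\Phi\pm1+O(\zeta^{-4}).
\end{equation}
Here $g_c^{-1}$ is the local inverse, and $\zeta$ and $\Phi$ are continued along the orbit. We take $W$ so large that the first error term is below $\frac1{100}$, and that the region considered lies within $\frac1{100}$ of $-\frac12$.

\smallskip
\noindent\textbf{Step 2: the two halves of the passage.}
Choose $n_0$ such that $\re\zeta>W$ at $q^{n_0}(-\frac34)$. The Julia set accumulates on $-\frac12$ along the repelling directions. So we can choose an iterated preimage $o$ of the cycle of type $\tau$ at which $\re\zeta<-W$. For $x$ near $-\frac34$ and $z$ near $o$, put
$$
\Phi_k^+(x)=\Phi(g_c^{n_0+k/2}(x))-\tfrac k2,\qquad \Phi_k^-(z)=\Phi(g_c^{-k/2}(z))+\tfrac k2 .
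$$
Write $\epsilon=-2\tau\pi i/T$ and assume $|T-k|\leq\sqrt k$.

We have $\Phi_k^+=\Phi\circ g_c^{n_0}+\sum_{j<k/2}r_j$, where $r_j$ is the second error term of \eqref{eq:abel} at the $j$-th step. By the first part of \eqref{eq:abel}, there is $C$ such that $r_j$ is holomorphic and $O((j+C)^{-4})$ on the whole disc $|\epsilon|\leq3.8/(j+C)$. Our values of $\epsilon$ satisfy $|\epsilon|(j+C)\leq\pi+o(1)$ for $j<k/2$. So $r_j$ differs from its first order Taylor polynomial in $\epsilon$ by $O(\epsilon^2(j+C)^{-2})$. The Taylor polynomials with $j\geq k/2$ add up to $O(k^{-3})$. The same holds backwards, and therefore
\begin{equation}\label{eq:fatou}
\Phi_k^\pm=\Phi_\infty^\pm+\epsilon\,\dot\Phi^\pm+O(k^{-2}),
\end{equation}
with coefficients independent of $k$ and $\epsilon$. The functions $\Phi^\pm_\infty$ are the Fatou coordinates of $g_{c_*}$. They are injective near $-\frac34$ and $o$, respectively.

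\smallskip
\noindent\textbf{Step 3: matching.}
The two half orbits end at $\zeta=\pm k/2+O(\log k)$. By \eqref{eq:zeta}, $u$ is a $T$-periodic function of $\zeta$. So both end points lie over the disc $|\zeta-k/2|<k/10$, on which $\Phi$ is injective. With a suitable fixed branch of the logarithm at $o$, the two continuations of $\Phi$ differ there by $T$.The map $x\mapsto u$ has two sheets, and $g_c$ exchanges them at each step. Since $k$ is even, whether the end points lie on the same sheet does not depend on $k$. We may assume that they do, replacing $n_0$ by $n_0+1$ otherwise. Thus $g_c^{n_0+k}(x)=z$ whenever
\begin{equation}\label{eq:match}
\Phi_k^+(x)+k=\Phi_k^-(z)+T.
\end{equation}

Take $x=\nu(c)$ and $z=z_0$. By Rouch\'e's theorem, \eqref{eq:match} has a unique solution $T$, and $T=k+O(1)$. This defines $c=\gamma_k(z_0)$. If $Z$ is a small disc around $o$, then for $z\in Z$ the equation
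$$
\Phi_k^+(x)-\Phi_k^+(\nu)=\Phi_k^-(z)-\Phi_k^-(z_0)
$$
defines the inverse branch in (i). Item (ii) follows from \eqref{eq:fatou} and $\epsilon=-2\tau\pi i/k+O(k^{-2})$.

Finally, $\Phi_k^\pm$ are bounded and holomorphic in $T$, so \eqref{eq:match} gives $|z_0-z_0'|=O(|T-T'|)$. Also $|c-c'|\asymp|T-T'|/k^2$ for $T,T'\asymp k$. Together with $T=k+O(1)$ this proves (iii).
\end{proof}

\section{Renormalization in Dimension One}
We now renormalize along an orbit which passes the parabolic point and then turns $N$ times around a cycle of period three. We then show how the digits control a marked point. The integer $N$ is large, and
$$
\Lambda=N\log61=2N\log|5\pm6i|.
$$
In this section the constants in $O(\cdot)$ do not depend on $N$, while those in $O_N(\cdot)$ may.

\subsection{The renormalization operators}
Fix a type. By Lemma \ref{lem:branch}, an inverse branch maps $\overline V$ into a linearization domain of the cycle of this type. Compose it with $N$ inverse turns around the cycle, and then with the branch which sends the cycle to the center of $Z$. Let $\psi_c:V\to Z$ be the continuation of this composition to $g_c$, and let $\mu(c)$ be the multiplier of the cycle. By linearization,
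$$
\log\Big(\mu^N\,\frac{\psi_c(x)-\psi_c(\xi)}{x-\xi}\Big)
$$
is holomorphic and $O(1)$ on $V^2$, for $(g,c)$ in a neighborhood of $(Q,-\frac34)$ independent of $N$.

It is convenient to treat $\gamma_k$ and $\Gamma_k$ as independent variables. A \emph{datum} is a triple $\mathbf d=(g,\gamma,\Gamma)$ of bounded holomorphic functions on $\Pp\times\D$, $Z$ and $Z^2$. Write $\mathbf d_k(g)=(g,\gamma_k,\Gamma_k)$, where $\gamma_\infty=c_*$. Let $\mathbf d$ be in a small fixed ball around $\mathbf d_\infty(Q)$.

For $\xi\in V$, the equation $z_0=\psi_{\gamma(z_0)}(\xi)$ has a unique solution, because its right side maps $Z$ into $\frac12Z$. Put $c=c(\xi)=\gamma(z_0)$ and, for $x\in V$,
\begin{equation}\label{eq:phi}
\phi(x)=\nu+(\psi_c(x)-z_0)\,\Gamma(z_0,\psi_c(x))=\nu+\mu^{-N}(x-\xi)\,\theta(\xi,x).
\end{equation}
The function $\log\theta$ is holomorphic and $O(1)$. If $\mathbf d=\mathbf d_k(g)$ with $k$ finite, then $\phi$ is an inverse branch of $g_c^{p-1}$, where $k\leq p\leq k+O_N(1)$, and $g_c^p(x_*)=\xi$.

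Let $\xi_0$ be the solution of $\xi=x_*(c(\xi))$, and let $A$ be the value of $\mu^Ng_c''(x_*)/(2\theta)$ at $x=\xi=\xi_0$. The new parameter and the new coordinate are
$$
c'=A\big(\xi-x_*(c(\xi))\big),\qquad X=A(x-x_*).
$$
Define $\pi(c')=c(\xi)$ and
$$
\chi=A(\phi^{-1}-x_*),\qquad Rg(c',X)=\chi\big(g_{\pi(c')}(x_*+X/A)\big).
$$
The map $Rg(c',\cdot)$ has critical point $0$ and critical value $c'$. Let $\mathcal N$ be the ball of radius $N^{-2}$ around $\mathbf d_\infty(Q)$.

\begin{lem}\label{lem:R}
For $\mathbf d\in\mathcal N$ these objects are holomorphic in $\mathbf d$, and
$$
|A|=e^{\Lambda/2+O(1)},\qquad \pi(\Pp)\subset\tfrac1{100}\Pp,\qquad \|Rg-Q\|=O(e^{-2N}).
$$
For $|\delta|<Ne^{-\Lambda}$,
\begin{equation}\label{eq:chi}
\chi(\nu+\delta)=c'+\delta\exp\big(2N\log\mu(c(\xi_0))+\ell(\mathbf d)+\omega(\mathbf d,c',\delta)\big),
\end{equation}
where $\ell$ and its derivative are $O(1)$, and $\omega=O(e^{-2N})$.
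\end{lem}
\begin{proof}
On $\mathcal N$ the function $N\log\mu$ varies by $O(1/N)$. This gives the size of $A$. Note that $e^{-\Lambda/2}\leq e^{-2.05N}$. For $c'\in\Pp$ we have $\xi-\xi_0=O(1/|A|)$. By Cauchy's estimates, with $a=g_c''(x_*)/2$ evaluated at $\xi_0$,
\begin{equation}\label{eq:two}
\begin{aligned}
\phi(x_*+X/A)-\nu&=aA^{-2}(X-c')\,e^{O((1+|X|)/|A|)},\\
g_c(x_*+X/A)-\nu&=aA^{-2}X^2\,e^{O((1+|X|)/|A|)}.
\end{aligned}
\end{equation}
This gives the bound on $Rg$, and \eqref{eq:chi} with $\ell=\log a-2\log\theta(\xi_0,\xi_0)$. The function $\ell$ is holomorphic and $O(1)$ on a ball independent of $N$, so its derivative is $O(1)$.
\end{proof}

Let $\B$ be the ball of radius $N^{-3}$ around $Q$. Choose $k_0$ such that $\mathbf d_k(\B)\subset\frac12\mathcal N$ for $k\geq k_0$. A \emph{digit} is $\infty$ or an even integer $k\geq k_0$. A type and a digit define a renormalization of every $g\in\B$.

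For finite $k$, the new parameter $c'=A(\psi_c^{-1}(z_0)-x_*(c))$ is an $O_N(1)$-Lipschitz function of $(z_0,c)$. By Proposition \ref{prop:gate}(iii), with $C$ depending on $N$,
\begin{equation}\label{eq:pi}
|\pi(c')-\pi(c'')|\geq\frac{|c'-c''|}{Ck^2}.
\end{equation}

\subsection{The exit branch}
Our wandering domain has to travel from deep renormalization levels back to shallow ones. It will do so along the following branch. It is an inverse branch of an iterate of the return map $\phi^{-1}\circ g_c$, read in the old coordinate $x$ at the source and in the new coordinate $X$ at the target.

\begin{lem}\label{lem:exit}
There is such a branch $E:2\Delta\to\frac14\Delta$, holomorphic in $(\mathbf d,c')\in\mathcal N\times\Pp$, for an iterate of order $O_N(1)$. On $\Delta$ we have $|E'|\leq\frac14$ and $1/|E'|=O_N(1)$.
\end{lem}
\begin{proof}
For $x\in2\Delta$ let $X_0=A(x-x_*)$. It has a holomorphic logarithm equal to $\Lambda/2+O(1)$. By \eqref{eq:two}, successive preimages can be chosen with
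$$
\log X_{j+1}=\tfrac12\log X_j+\tfrac12\log(1-c'/X_j)+O(|X_j|/|A|).
$$
Take $n$ with $2\leq2^{-n}\Lambda/2<4$. By induction $|X_j|\geq45$ for $j<n$, and $\log X_n$ is within $\frac1{10}$ of $2^{-n}\Lambda/2$. So $X_n\in S$. Continue with the inverse branch from $S$ into $\frac14\Delta$, which persists for $Rg$.

The upper bound on $|E'|$ is Cauchy's estimate. The lower bound holds because the return map has derivative $O_N(1)$.
\end{proof}

Let the digit be finite. The orbit of $g_c$ from $\phi(x)$ to $x\in V$ is a \emph{return orbit}. The orbit from $\chi^{-1}(E(x))$ to $x\in2\Delta$ is an \emph{exit orbit}. Both have length $O_N(k)$ and lie in $\D(0,2)$. Except at their last point, $1/|g_c'|=O_N(1)$ along them.

\subsection{Control of a marked point}
A \emph{state} is a triple $s=(g,t,u)$, where $g\in\B$, the function $t:\Pp\to\Delta$ is holomorphic, and $u$ is bounded and holomorphic on $\Pp$. It describes a target $t$ and a marked point $\nu+e^u$ near the critical value. If $|e^u|<\frac12Ne^{-\Lambda}$, its renormalization with digit $k$ is
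$$
\Ren_ks=\big(Rg,\ E(t\circ\pi),\ u\circ\pi+2N\log\mu+\ell+\omega\big).
$$
The last terms are those of \eqref{eq:chi}, with $\delta=e^{u\circ\pi}$. Thus the marked point is carried by $\chi$, and $\re u$ increases by $\Lambda+O(1)$. When several renormalizations are composed, \emph{their types always alternate}.

Let $\osc u$ be the diameter of $u(\Pp)$. The new state has $\osc u\leq\frac12$ if the old one has $\osc u\leq1$. The same is true whenever $k=\infty$, since $\pi$ is then constant. By Proposition \ref{prop:gate}(ii) and Cauchy's estimates, for $g\in\frac34\B$ and $t(\Pp)\subset\frac34\Delta$,
\begin{equation}\label{eq:expand}
\Ren_k=\Ren_\infty+k^{-1}\dot\Ren+O_N\big((1+\osc u)k^{-2}\big),\qquad \|\dot\Ren\|+\|D\Ren_k\|=O_N(1+\osc u).
\end{equation}
The \emph{error} of a state is
$$
\Err(s)=u(c_*)-\log\big(t(c_*)-\nu(c_*)\big).
$$
Here $t-\nu$ is close to $\frac54$ and the logarithm is the principal one. The error is in $2\pi i\Z$ exactly when the marked point hits the target at the parabolic parameter.

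\begin{lem}\label{lem:two}
Let $s$ have $g\in\frac12\B$, $t(\Pp)\subset\frac12\Delta$ and $\osc u\leq\frac12$. Suppose that $n$ renormalizations with infinite digits lead to a state with $\re\Err\leq1$. Replace the first two digits by $k_1,k_2$. If $n,k_1,k_2$ are large, depending on $N$, the final error changes by
$$
\frac{\kappa^{(1)}}{k_1}+\frac{\kappa^{(2)}}{k_2}+O_N(k_1^{-2}+k_2^{-2}).
$$
The numbers $\kappa^{(j)}$ do not depend on $k_1,k_2$, and equal $N\kappa_\tau+O(1)$ for the two types $\tau$.
\end{lem}
\begin{proof}
Let $(\dot g,\dot t,\dot u)$ be a tangent vector at a state with $\osc u\leq1$, and let primes denote images under $\Ren_\infty$. Lemmas \ref{lem:R} and \ref{lem:exit} and Cauchy's estimates give
\begin{gather*}
\|\dot g'\|=O(e^{-N})\|\dot g\|,\qquad \|\dot t'\|\leq\tfrac14\|\dot t\|+O_N(\|\dot g\|),\\
\dot u'=\big(1+O(e^{-N}|e^{u'}|)\big)\dot u(c_*)+O(N\|\dot g\|).
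\end{gather*}
Along our orbit $|e^u|$ grows geometrically up to a bounded value. So the error after $m$ infinite digits has derivative
\begin{equation}\label{eq:tail}
(1+O(e^{-N}))\,\dot u(c_*)+O(N\|\dot g\|)+O_N(2^{-m})(\|\dot g\|+\|\dot t\|).
\end{equation}
The same inequalities show that nearby orbits stay nearby. Hence this error is holomorphic, with bounded derivative, on a ball of radius independent of $m$. Its second derivative is therefore $O_N(1)$.

The $g$-component of $\dot\Ren$ is $O(e^{-N})$. Its $u$-component is $2N\dot\gamma\,\partial_c\log\mu+O(1)$, which equals $N\kappa_\tau+O(1)$ by \eqref{eq:kappa}. Now insert \eqref{eq:expand} in \eqref{eq:tail}.
\end{proof}

We take $N$ so large that the cone spanned by $\kappa^{(1)}$ and $\kappa^{(2)}$ contains $\{|\im z|\leq\frac16\re z\}$. This is possible because $\frac{10}{49}>\frac16$.

\begin{prop}\label{prop:steer}
Let $s$ have $g\in\frac12\B$ and $t(\Pp)\subset\frac12\Delta$, with $\sup\re u$ sufficiently negative. Put $H=-\re u(c_*)$. There is $h$ with $|h\Lambda-H|\leq H/100$ such that, for every $\rho\in[e^{-h^2},e^{-h}]$, some word of $h$ digits has the following properties.
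\begin{itemize}
\item The final error is within $\rho$ of $2\pi i\Z$.
\item The first and last digits are infinite, and so is one of any three consecutive digits.
\item The finite digits are $O_N(1/\rho)$.
\end{itemize}
\end{prop}
\begin{proof}
Start with infinite digits only. Choose $h$, and add a multiple of $2\pi i$ to $u$, so that the final error is $-e_0$ with
$$
40\leq\re e_0\leq40+2\Lambda,\qquad|\im e_0|\leq\pi .
$$
Then $h\Lambda=H(1+O(1/\Lambda))+O_N(1)$, as required.

Let $\sigma>0$ be small, depending on $N$. Divide the segment from $e_0$ to $\sigma$ into equal parts of length between $\sigma/2$ and $\sigma$. Continue the list of division points with $\sigma^{3/2},\sigma^{9/4},\dots$. This gives a sequence $e_j\to0$ whose steps $d_j=e_j-e_{j+1}$ satisfy
$$
|\im d_j|\leq\tfrac1{10}\re d_j,\qquad \tfrac14|d_{j-1}|^{3/2}\leq|d_j|\leq\sigma .
$$

Suppose that only digits among the first $3j$ have been changed, and that the final error $\Err$ is $-e_j+O_N(|d_{j-1}|^2)$. Then $-e_{j+1}-\Err=d_j(1+o(1))$ as $\sigma\to0$. Apply Lemma \ref{lem:two} at the positions $3j+2$ and $3j+3$. The number $-e_{j+1}-\Err$ is a combination of $\kappa^{(1)},\kappa^{(2)}$ with positive coefficients comparable to $|d_j|$. These coefficients are within $O_N(|d_j|^2)$ of reciprocals of even integers $k_1,k_2$. With these two digits the error becomes $-e_{j+1}+O_N(|d_j|^2)$. The constant does not depend on the previous steps.

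Stop at the first $j$ with $|e_j|\leq\rho/2$. Then $|\Err|\leq\rho$, and all finite digits are $O_N(1/\rho)$. There were $O_N(\log h)$ steps, so at each of them enough infinite digits remained to apply Lemma \ref{lem:two}.
\end{proof}

\section{Renormalization of H\'enon-like Families}
In this section we transfer the construction to dimension two and build the folds. From now on $N$ is fixed. It is so large that the $O(1)$ terms in $\log|A|=\Lambda/2+O(1)$ and $\log|\chi'|=\Lambda+O(1)$ are below $\Lambda/1000$. Other constants may depend on $N$.

\subsection{Shadowing}
An orbit of $f_c$ is a sequence with $x_{j+1}=F(c,x_j,x_{j-1})$. We omit $c$ from the notation.

\begin{lem}\label{lem:shadow}
Let $F$ have one-dimensional part $g\in\B$ and large dissipation $\beta$, with tolerance $\frac1{50}$. Let $z_1,\dots,z_n$ be an orbit of $g$ in $\D(0,2)$, with $n\leq\sqrt\beta$ and $1/|g'(z_j)|=O(1)$ for $j<n$. For every $x_0\in\D$ there is a unique orbit $x_0,\dots,x_n$ of $f$ with $x_n=z_n$ and $|x_1-z_1|\leq e^{-\beta/10}$. It depends holomorphically on the data, $|x_j-z_j|\leq e^{-0.8\beta}$, and
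$$
\log\Big|\frac{\partial x_1}{\partial x_n}\Big|=O(n),\qquad
\log\Big|\frac{\partial x_{n-1}}{\partial x_0}\Big|=\sum_{j=1}^{n-1}\log|\partial_yF(x_j,x_{j-1})|+O(n).
$$
\end{lem}
\begin{proof}
We have $|F-g|\leq e^{-0.9\beta}$. For $|x_1-z_1|\leq2e^{-\beta/10}$, induction gives $|x_j-g^{j-1}(x_1)|\leq e^{O(n)-0.9\beta}$. The derivative of $g^{n-1}$ at $z_1$ has modulus $e^{O(n)}$, and its second derivative on this disc is at most $e^{O(n)}$. So $g^{n-1}$ is almost affine there, and so is $x_1\mapsto x_n$. This gives everything but the last formula. For that one, $\partial x_{n-1}/\partial x_0$ at fixed $x_n$ is the Jacobian of $f^{n-1}$ divided by $\partial x_n/\partial x_1$.
\end{proof}

\subsection{The tower}
Fix a large integer $i_0$. The levels of renormalization are numbered from $i_0$, and level $l$ has type $(-1)^l$. No constant below depends on $i_0$, or on the digits.

\begin{defin}
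Let $\mathcal K_l$ be the set of multiples of $2C_0$ in $[e^{l^2},2e^{l^2}]$. Level $l$ is \emph{free} if its digit $k_l$ is in $\mathcal K_l$. A word $(k_l)_{l\geq i_0}$ is \emph{admissible} if one of any three consecutive levels is free, and $k_l\leq e^{l^{7/4}}$ at the levels which are not free.
\end{defin}

From now on $F=F_{i_0}$ is a H\'enon-like family such that
\begin{equation}\label{eq:hyp}
\|F-Q\|<\tfrac12N^{-3},\quad\text{with dissipation }\beta_{i_0}\geq e^{i_0^3}\text{ and tolerance }\tfrac1{100}.
\end{equation}
Given an admissible word, let $p_l=k_l+O(1)$ be the return times and put $\beta_{l+1}=p_l\beta_l$. Since $\log\beta_{l+3}\geq\log\beta_l+l^2$,
\begin{equation}\label{eq:beta}
\beta_l\geq e^{l^3/10}.
\end{equation}

\begin{lem}\label{lem:tower}
There are H\'enon-like families $F_l$, with dissipation $\beta_l$, tolerance $\frac1{50}$ and one-dimensional parts $g_l\in\frac12\B$, with the following properties. Let $\pi_l,A_l,\chi_l,E_l$ be the objects associated to $g_l$ and $k_l$, and relate the parameters of levels $l$ and $l+1$ by $c=\pi_l(c')$.
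\begin{itemize}
\item[(i)] There is an embedding $\iota_l:\D'\times\D\to\D^2$ with $f_l^{p_l}\circ\iota_l=\iota_l\circ f_{l+1}$ on $\D^2$. The intermediate iterates stay in $\D^2$.
\item[(ii)] Up to errors at most $e^{-\beta_l/2}$, we have $F_{l+1}=Rg_l$ and the first coordinate of $\iota_l^{-1}(x,y)$ is $\chi_l(x)$. The second coordinate is exactly $A_l(y-x_*)$.
\item[(iii)] There are holomorphic functions $E_l^1,E_l^2$ on $2\Delta\times\D$, with values in $\frac12\Delta$ and $\D(0,3)$, such that a fixed iterate of $f_l$ maps $\iota_l(E_l^1(x,Y),Y)$ to $(x,E_l^2(x,Y))$ through $\D^2$. Up to errors at most $e^{-\beta_l/2}$, we have $E_l^1=E_l(x)$, and $E_l^2$ is independent of $Y$.
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{eq:beta}, Lemma \ref{lem:shadow} applies to the return orbits and exit orbits of level $l$. For $(X,Y)\in\D'\times\D$, shadow the return orbit which ends at $x_p=x_*+X/A$, with $x_0=x_*+Y/A$. Put $\iota_l(X,Y)=(x_1,x_0)$. This can be done for $X\in2\D'$, and $x_1$ is within $e^{-0.8\beta_l}$ of the almost affine function $\chi_l^{-1}(X)$. So $\iota_l$ is an embedding.

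If $X\in\D$, then $x_{p+1}$ is within $e^{-0.9\beta_l}$ of $g_l(x_p)$. Hence $(x_{p+1},x_p)=\iota_l(X',X)$ for a unique $X'$, which we call $F_{l+1}(X,Y)$. This gives (i) and (ii). The function $F_{l+1}$ is injective in $Y$ because $f_l$ is injective. By Lemma \ref{lem:shadow}, $\log|\partial_YF_{l+1}|$ is a sum of $p_l$ values of $\log|\partial_yF_l|$, plus $O(p_l)$. So the tolerance increases by $O(1/\beta_l)$, and stays below $\frac1{50}$.

For (iii), shadow the exit orbit which ends at $x$, again with $x_0=x_*+Y/A$.
\end{proof}

A \emph{point of level $l$} is a point of $\D^2$ identified with its image under $\iota_{i_0}\circ\dots\circ\iota_{l-1}$. By (i), an orbit of $f_l$ in $\D^2$ is part of an orbit of $f$ in $\D^2$. Objects of level $l$ are functions of the parameter of level $l$, which determines the parameters of the lower levels.

\subsection{The folds}
A \emph{fold} is a pair $(i,m)$, where $i$ is a free level and $i\leq m\leq k_i/2$. Its \emph{depth} is
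$$
D=m\beta_i .
$$
It stands for the following itinerary. A point of a deep level $l$ exits to level $i$, where it lies near $\frac12$. One step later it is near the parabolic point, where it joins a return orbit $m$ steps before its end. It then passes the critical point and enters level $l$ again.

\begin{prop}\label{prop:fold}
There is $C_1$ with the following property. For every fold, and every $l$ with $\sqrt D\leq l\leq0.8D/\Lambda$, there are holomorphic functions $t_l:\Pp\to\frac12\Delta$ and $v_l,y_l:\Pp\to\C$, which depend only on the digits below level $l$, such that:
\begin{itemize}
\item[(i)] $\big|\log|v_l-\nu|+D-l\Lambda\big|\leq0.03D$ and $|y_l-x_*|\leq e^{l\Lambda-0.97D}$.
\item[(ii)] $|t_{l+1}-E_l(t_l\circ\pi_l)|\leq e^{-l^5}$, if $l+1$ is in the same range.
\item[(iii)] Let $e^{-D^2}\leq\rho\leq e^{-C_1D}$. A fixed iterate of $f$ maps every point $(x,y)$ of level $l$ with $|x-t_l|<\rho$, through $\D^2$, to a point $(X,Y)$ of level $l$ with
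$$
|X-v_l|\leq e^{C_1D}\rho^2,\qquad|Y-y_l|\leq e^{C_1D}\rho .
$$
\end{itemize}
\end{prop}

\begin{proof}
Call a quantity \emph{negligible} if it is $O(e^{-\beta_{l-1}/2})$. By \eqref{eq:beta}, it is then below $e^{-l^6}\leq e^{-D^3}$. Also $i^3\leq10\log D$, so $i$ is much smaller than $l$.

\smallskip
\noindent\textbf{Step 1: the effect of the past.}
For $Y\in\D$, let $z_1,\dots,z_p$ be the return orbit of level $i$ which ends at $x_*+Y/A$. The points $z_{p-m-1}$ and $z_{p-m}$ are within $\frac1{100}$ of $-\frac12$. Shadow $z_{p-m},\dots,z_p$, preceded by an arbitrary value $s\in\D$, and iterate once more. The result has the form $\iota_i(W_{i+1}(Y,s),Y)$.

The function $s\mapsto W_{i+1}(Y,s)$ is injective, because $f_i$ is. By Lemma \ref{lem:shadow}, $\log|\partial_sW_{i+1}|$ is a sum of $m+1$ values of $\log|\partial_yF_i|$, plus $O(m)$. So it is within $0.021D$ of $-D$. By the definition of $F_{i+1}$ and the uniqueness in Lemma \ref{lem:shadow}, we have $g_{i+1}(Y)=W_{i+1}(Y,s_0)$, where $s_0$ is close to $z_{p-m-1}$. For $s\in\Delta$ we have $|s-s_0|\asymp1$. Koebe's distortion theorem gives
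$$
\big|\log|W_{i+1}(Y,s)-g_{i+1}(Y)|+D\big|\leq0.022D .
$$

\smallskip
\noindent\textbf{Step 2: entering the deeper levels.}
For $i<n<l$, $s\in\Delta$ and $Y'\in\D$, put $Y=x_*+Y'/A_n$. Define $W_{n+1}$ by
$$
\iota_n(W_{n+1}(Y',s),Y')=(W_n(Y,s),Y).
$$
The point $\iota_n(g_{n+1}(Y'),Y')$ is an image of $f_n$. So its first coordinate is within $e^{-0.9\beta_n}$ of $g_n(Y)$. Hence $\delta_n=W_n-g_n$ satisfies
$$
|\delta_{n+1}|=e^{\Lambda_n}\big|\delta_n+O(e^{-0.9\beta_n})\big|,\qquad|\Lambda_n-\Lambda|\leq\Lambda/500 .
$$
Here $\beta_n\geq k_i\beta_i\geq2D$, so the error term is irrelevant. By induction all the $W_n$ are defined, and
\begin{equation}\label{eq:delta}
\big|\log|\delta_l|+D-l\Lambda\big|\leq0.025D\qquad\text{on }\D\times\Delta .
\end{equation}

\smallskip
\noindent\textbf{Step 3: the exit.}
The point $z_{p-m}$ has a second preimage $z^*\in\frac14\Delta$. Shadow $z^*,z_{p-m},\dots,z_p$, preceded by a value $\eta\in\D$. Call $\Sigma(\eta,Y)\in\frac12\Delta$ the point which shadows $z^*$. From here on $Y$ is the second coordinate at level $l$, of which the one at level $i+1$ is an affine function.

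Given $y,Y\in\D$, consider the equations
$$
\xi_i=\Sigma(\eta_i,Y),\quad \eta_l=y,\qquad
\xi_{n+1}=E_n^1(\xi_n,\eta_{n+1}),\quad \eta_n=E_n^2(\xi_n,\eta_{n+1})\quad(i\leq n<l).
$$
Their right sides map a product of copies of $\Delta$ and $\D$ into the product of the halved discs. This map contracts the Kobayashi metric by the factor $\frac12$. So there is a unique solution, and it is holomorphic in all variables. Put
$$
T_l(y,Y)=\xi_l,\qquad w_l(y,Y)=W_l(Y,\xi_i).
$$
By construction, a fixed iterate of $f$ maps the point $(T_l,y)$ of level $l$ to $(w_l,Y)$. The variable $y$ enters only through $E^1_{l-1}$ and $E^2_{l-1}$. Therefore changing it has a negligible effect on $T_l$ and $w_l$.

Now fix $y$ and differentiate the equations in $Y$. We have $d\eta_l=0$. By Lemma \ref{lem:tower}(iii) and downward induction on $n$, we get $|d\xi_{n+1}|\asymp|d\xi_n|$ and $|d\eta_n|=O(|d\xi_n|)$, with uniform constants. Since $\partial_\eta\Sigma=O(e^{-\beta_i/2})$, also $|d\xi_i|\asymp|\partial_Y\Sigma\,dY|$. By Lemma \ref{lem:shadow}, $\log|\partial_Y\Sigma|=O(m+l)$. Thus, for some constant $C\geq1$,
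\begin{equation}\label{eq:T}
|\partial_YT_l|\geq e^{-CD}.
\end{equation}

\smallskip
\noindent\textbf{Step 4: the critical point.}
By \eqref{eq:delta}, $w_l(0,\cdot)$ has a unique critical point $y_l$ in $\frac12\D$. It is nondegenerate, and $|y_l-x_*|=O(\sup|\delta_l|)$. Put
$$
v_l=w_l(0,y_l),\qquad t_l=T_l(0,y_l).
$$
Then $v_l-\nu$ is a value of $\delta_l$, plus $O(\sup|\delta_l|^2)$. Since $l\Lambda\leq0.8D$, \eqref{eq:delta} shows that the second term is much smaller than the first. This proves (i).

Let $Y=x_*+Y'/A_l$. By Lemma \ref{lem:tower}, up to negligible errors,
$$
w_{l+1}(0,Y')=\chi_l(w_l(0,Y)),\qquad T_{l+1}(0,Y')=E_l(T_l(0,Y)).
$$
So the two critical points correspond to each other up to a negligible error, and (ii) follows.

Finally, $T_l$ is bounded and satisfies \eqref{eq:T}. Let $e^{-D^2}\leq\rho\leq e^{-4CD}$. Every $(x,y)$ with $|x-t_l|<\rho$ then has the form $(T_l(y,Y),y)$, with $|Y-y_l|\leq4e^{CD}\rho$. For this $Y$, the difference $w_l(y,Y)-v_l$ is $O(|Y-y_l|^2)$ plus a negligible term. This proves (iii) with $C_1=4C$.
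\end{proof}

\section{The Wandering Domain}
We now choose the digits in such a way that the critical value of each fold falls on the critical point of the next one.

\subsection{The sequence of folds}
Given an admissible word, consider for every free level $i$ the folds $(i,m)$ with
$$
m=\lfloor(3/2)^n\rfloor,\qquad n\geq i,\qquad m\leq\tfrac12e^{i^2}.
$$
List all of them in lexicographic order. Let $D_1,D_2,\dots$ be their depths. The functions given by Proposition \ref{prop:fold} for the $j$-th fold are denoted by $t_l^j,v_l^j,y_l^j$. Put
$$
L_j=(C_1+3)\sum_{n\geq0}2^{-n}D_{j+n}.
$$

\begin{lem}\label{lem:depths}
For every $j$, we have $1.4D_j\leq D_{j+1}\leq D_j^{1.01}$ and $L_j\leq D_j^{1.1}$.
\end{lem}
\begin{proof}
Within a level $i$, the ratio of consecutive depths is in $[1.4,1.6]$, and there are more than $2i^2+1$ folds. The last one has $m\asymp p_i$. At most two levels separate $i$ from the next free level. So the ratio at the change of level is between $1.4$ and $e^{3i^{7/4}}$. Since $\log D_j\geq i^3/10$, the first claim follows.

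The terms $2^{-n}D_{j+n}$ decrease by a factor at least $0.8$ at each step within a level. Over a whole level and the following change they are multiplied by at most $0.8^{2i^2}e^{3i^{7/4}}<\frac12$. Hence $L_j=O(e^{3i^{7/4}}D_j)$, where $i$ is the level of the $j$-th fold.
\end{proof}

\subsection{The choice of the digits}
We build the word in blocks $a_{j-1}\leq l<a_j$. Level $i_0$ will be free, and this determines $D_1$. Put $a_0=\lfloor D_1/(2\Lambda)\rfloor$ and let all levels below $a_0$ be free. The induction hypothesis is that the digits below $a_{j-1}$ form an admissible word, and that
\begin{equation}\label{eq:IH}
D_{j+1}^{0.9}\leq a_{j-1}\leq0.75D_j/\Lambda .
\end{equation}
It holds for $j=1$. By \eqref{eq:beta}, the folds $j$, $j+1$ and $j+2$ belong to levels far below $a_{j-1}$, so they are already determined.

\begin{prop}\label{prop:block}
Assume \eqref{eq:IH}. One can choose $a_j$, and prescribe some of the digits $k_l$ with $a_{j-1}<l<a_j$, so that the following holds for every choice of $k_l\in\mathcal K_l$ at the remaining levels $a_{j-1}\leq l\leq a_j$.
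\begin{itemize}
\item[(i)] The word is admissible, $|a_j\Lambda-D_j|\leq0.05D_j$, and \eqref{eq:IH} holds for $j+1$.
\item[(ii)] For every parameter in $\pi_{a_j}(\Pp)$, the point $(v^j_{a_{j-1}},y^j_{a_{j-1}})$ of level $a_{j-1}$ is also a point of level $a_j$. Its coordinates $(\hat v,\hat y)$ at that level satisfy
$$
|\hat v-t^{j+1}_{a_j}|\leq3e^{-D_j^{3/2}},\qquad|\hat y|\leq1 .
$$
\end{itemize}
\end{prop}

\begin{proof}
Write $D=D_j$ and $a=a_{j-1}$. Consider the state
$$
s_a=\big(g_a,\ t_a^{j+1},\ \log(v_a^j-\nu)\big).
$$
By Proposition \ref{prop:fold}(i), $\re u$ is within $0.03D$ of $a\Lambda-D\leq-D/4$. On $\frac12\Pp$ we get $\osc u=O(D)$ from the Borel--Carath\'eodory inequality. Only the restriction of $u$ to this disc enters the first renormalization.

Apply Proposition \ref{prop:steer} with $\rho=e^{-D^{3/2}}$; this is allowed because $h\asymp D$. Put $a_j=a+h$. Prescribe the finite digits of the resulting word, and let the levels with infinite digit be free. The prescribed digits are $O(e^{D^{3/2}})$, and $D^{3/2}\leq a^{5/3}$. So the word is admissible. The bound on $h$ gives $|a_j\Lambda-D|\leq0.05D$. With Lemma \ref{lem:depths} this proves (i).

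Let $s_l^0$, $a\leq l\leq a_j$, be the successive renormalizations of $s_a$ by the word of Proposition \ref{prop:steer}. Let $(\hat v_l,\hat y_l)$ be the coordinates of our point at level $l$, and put
$$
s_l=\big(g_l,\ t_l^{j+1},\ \log(\hat v_l-\nu)\big).
$$
We show by induction on $l$ that these are defined, and that
\begin{equation}\label{eq:compare}
|\hat y_l-x_*|\leq e^{-D/20},\qquad\|s_l-s_l^0\|\leq C^{\,l-a}De^{-a^2}.
\end{equation}

By Lemma \ref{lem:tower}(ii), $\hat y_l-x_*$ is multiplied by $A_l$ at each step, up to an error $O(e^{-\beta_l/2})$. The first inequality follows, because
$$
a\Lambda-0.97D+0.51(a_j-a)\Lambda\leq-0.06D .
$$
For the second, we have $|\hat v_l-\nu|\geq e^{-2D}$. So Lemma \ref{lem:tower}(ii) and Proposition \ref{prop:fold}(ii) give $s_{l+1}=\Ren_{k_l}s_l+O(e^{-l^5})$. By \eqref{eq:expand}, replacing a free digit by $\infty$ causes an error $O(De^{-a^2})$. After the first step $\osc u\leq1$, and the operators are uniformly Lipschitz. This proves \eqref{eq:compare}. It also keeps $(\hat v_l,\hat y_l)$ in the image of $\iota_l$ for $l<a_j$, since $|e^u|$ increases along the states $s_l^0$ to a value smaller than $2$.

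As $a_j\leq a^{10/9}$, the second bound in \eqref{eq:compare} is much smaller than $\rho$. Level $a_j$ is free, so $\pi_{a_j}(\Pp)$ lies within $O(e^{-a_j^2})$ of $c_*(g_{a_j})$. Finally $\Err(s^0_{a_j})$ is within $\rho$ of $2\pi i\Z$, and $|t-\nu|<\frac32$. This proves (ii).
\end{proof}

Let $\mathcal T$ be the set of infinite words obtained in this way. At every level the digit is either prescribed by the earlier digits, or an arbitrary element of $\mathcal K_l$. Each word in $\mathcal T$ defines a parameter by
\begin{equation}\label{eq:param}
\{c\}=\bigcap_l\pi_{i_0}\circ\dots\circ\pi_l(\Pp).
\end{equation}
For this parameter all levels are defined. The maps $\iota_l$ are uniform contractions, so the bidiscs of successive levels shrink to a point $z_\infty$, the \emph{tip}.

\subsection{The orbit of the domain}

\begin{prop}\label{prop:domain}
Let $c$ be given by \eqref{eq:param}. There are a nonempty open set $B$, whose forward orbit under $f_c$ stays in $\D^2$, and times $n_j\to\infty$, such that $f_c^{n_j}\to z_\infty$ uniformly on $B$. The tip is not periodic.
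\end{prop}
\begin{proof}
Let $B_j$ be the set of points $(x,y)$ of level $a_{j-1}$ with $|x-t^j_{a_{j-1}}|<e^{-L_j}$. We claim that an iterate of $f$ maps $B_j$ into $B_{j+1}$.

By Lemma \ref{lem:depths}, Proposition \ref{prop:fold}(iii) applies with $\rho=e^{-L_j}$. The image of a point of $B_j$ differs from $(v^j_{a_{j-1}},y^j_{a_{j-1}})$ by at most $e^{C_1D_j-2L_j}$ in the first coordinate, and by at most $e^{-3D_j}$ in the second. By Lemma \ref{lem:tower}(ii), passing to level $a_j$ multiplies each of these differences by at most $e^{2D_j}$, and adds an error below $e^{-D_j^2}$. By Proposition \ref{prop:block}(ii), the image is therefore a point $(X,Y)$ of level $a_j$, with
$$
|X-t^{j+1}_{a_j}|\leq e^{(C_1+2)D_j-2L_j}+4e^{-D_j^{3/2}}.
$$
Now $L_{j+1}=2L_j-2(C_1+3)D_j$ and $L_{j+1}\leq D_j^{1.2}$. So the right side is smaller than $e^{-L_{j+1}}$. This proves the claim, and we take $B=B_1$.

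Suppose that the tip has period $n$. Choose a free level $l$ with $k_l>n$. At level $l$ the tip is a point $(x_1,x_0)$ in the image of $\iota_l$, so $x_0$ is close to $0$. By Proposition \ref{prop:gate}(i), the points $x_1,\dots,x_{k_l}$ stay away from $0$. But $f_l^n$ is conjugate to an iterate of $f^n$, so $x_n=x_0$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:wander}
Let $f$ be a polynomial automorphism of $\C^2$ of dynamical degree at least $2$. Let $B$ be a nonempty connected open set with bounded forward orbit. If a sequence of iterates of $f$ converges on $B$ to a point $z_\infty$ which is not periodic, then $B$ lies in a wandering Fatou component.
\end{lem}
\begin{proof}
The set $B$ lies in a Fatou component $\Omega$ on which the iterates are locally bounded. By the identity principle, $f^{n_j}\to z_\infty$ on all of $\Omega$. If $\Omega$ is not wandering, then $f^n(\Omega)=\Omega$ for some $n\geq1$, since $f$ is invertible. For $z\in\Omega$ we get $f^n(z_\infty)=\lim f^{n_j}(f^n(z))=z_\infty$, a contradiction.
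\end{proof}

\section{Hausdorff Dimension}
In this section we estimate the dimension of the parameter set, and we deduce Theorem A and Theorem B.

\subsection{One-parameter families}

\begin{theo}\label{theo:local}
Let $F$ be a H\'enon-like family satisfying \eqref{eq:hyp}. The parameters $c\in\Pp$ for which the conclusions of Proposition \ref{prop:domain} hold form a set of Hausdorff dimension at least $\frac12$.
\end{theo}
\begin{proof}
Choose every free digit uniformly in $\mathcal K_l$. This defines a probability measure on $\mathcal T$. Let $\mathbf m$ be its image under \eqref{eq:param}.

Two words of $\mathcal T$ first differ at a level $n$ which is free for both. By Proposition \ref{prop:gate}(iii), their parameters of level $n$ are at distance at least $1/(Ck_n^2)$. Fix a word, with parameter $c$, and put
$$
r_l=\prod_{n\leq l}\frac1{Ck_n^2}.
$$
By \eqref{eq:pi}, every word whose parameter is in $\D(c,r_l)$ agrees with the given one up to level $l$. Since $\#\mathcal K_n\asymp k_n$ at free levels,
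$$
\log\mathbf m(\D(c,r_l))\leq-\sum_{n\leq l,\ n\text{ free}}\log k_n+O(l).
$$

By admissibility, $\sum_{n\leq l}\log k_n\asymp l^3$ for large $l$. The levels which are not free contribute at most $l^{11/4}$ to this sum, and $\log k_{l+1}=O(l^2)$. Hence $\log\mathbf m(\D(c,r))\leq(\frac12-o(1))\log r$ for $r_{l+1}<r\leq r_l$. So $\mathbf m$ has lower local dimension at least $\frac12$ at every parameter \eqref{eq:param}. The mass distribution principle gives the theorem.
\end{proof}

\subsection{Polynomial automorphisms}\label{sub:AB}
We use two standard facts about Hausdorff dimension, see \cite[Chapters 7 and 8]{Ma}. If $X\subset\R^n\times\R^2$ has slices of dimension at least $s$ over all points of a nonempty open subset of $\R^n$, then $\dim X\geq n+s$. Moreover $\dim(X\times\R^n)=\dim X+n$ for every set $X$.

\begin{proof}[Proof of Theorem A]
If $b\neq0$ is small, then $F=x^2+c-by$ satisfies \eqref{eq:hyp}. Theorem \ref{theo:local} and Lemma \ref{lem:wander} give the second item.

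The same holds for $F=x^2+c+r(x)-by$, where $r$ is any small polynomial of degree $d$ with $r(0)=0$. The pairs $(r,b)$ fill an open subset of $\C^{d+1}$. So, among all maps $(P(x)-by,x)$ with $\deg P=d$, those with a wandering Fatou component form a set of dimension at least $2d+2+\frac12$. This set is invariant under conjugation by the maps $(x,y)\mapsto(sx+t,sy+t)$. These conjugations identify the space of all such maps, locally, with $\mathcal H_d\times\C^2$. Subtracting $4$ gives the first item.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \cite{DL}, parameters with a homoclinic tangency are dense in the bifurcation locus of a family with $|\mathrm{Jac}|<d^{-2}$. By \cite{Du}, these tangencies can be chosen quadratic, and unfolding with positive speed along some holomorphic disc in $\mathcal M$. Take one in the given open set, and choose local coordinates in which this disc is an axis. By the implicit function theorem, all nearby parallel discs contain a tangency of the same kind.

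By Lemma \ref{lem:PT} in the Appendix, each of these discs contains a small disc on which an iterate is conjugate to a family satisfying \eqref{eq:hyp}. Theorem \ref{theo:local} and Lemma \ref{lem:wander} give dimension at least $\frac12$ in each slice. The total dimension is therefore at least $2(n-1)+\frac12$.
\end{proof}

\section{Appendix}
We prove the rescaling lemma of Palis and Takens \cite{PT} in the holomorphic form used above.

\begin{lem}\label{lem:PT}
Let $(f_\lambda)$ be a holomorphic one-parameter family of dissipative polynomial automorphisms. Suppose that $f_0$ has a quadratic homoclinic tangency which unfolds with positive speed. Then there are nonconstant affine maps $\lambda_n:\Pp\to\C$ tending to $0$, and H\'enon-like families $F_n$ tending to $Q$, with the following properties. The map $(X,Y)\mapsto(F_n(c,X,Y),X)$ on $\D^2$ is conjugate to a restriction of an iterate of $f_{\lambda_n(c)}$, and $\log|\partial_YF_n|=-\beta_n+O(1)$ with $\beta_n\to\infty$.
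\end{lem}
\begin{proof}
We may assume that the saddle is fixed. Let $\mu_u,\mu_s$ be its eigenvalues, so that $|\mu_u\mu_s|<1$. Take coordinates on a small bidisc in which the local unstable and stable manifolds are $\{y=0\}$ and $\{x=0\}$. An orbit $(x_j,y_j)$ of length $n$ in the bidisc is determined by $(y_0,x_n)$. Along it $\sum(|x_j|+|y_j|)$ is small, so
$$
x_0=\mu_u^{-n}x_ne^{\alpha_1},\qquad y_n=\mu_s^ny_0e^{\alpha_2},
$$
where $\alpha_1,\alpha_2$ are holomorphic in $(\lambda,y_0,x_n)$ and uniformly small.

A fixed iterate $G=(G_1,G_2)$ maps a point of tangency $(x^*,0)$ to $(0,y^*)$, both well inside the bidisc. At this point and $\lambda=0$ we have $G_1=\partial_xG_1=0$, while $\partial_x^2G_1$ and $\partial_\lambda G_1$ are nonzero. Since $G$ is invertible, $\partial_yG_1$ and $\partial_xG_2$ are nonzero as well.

Let $\xi_-,\xi$ be near $x^*$. There is a unique point $(\xi_-,y)$, with $y$ small, which $f^n\circ G$ maps along such an orbit to a point with first coordinate $\xi$. For this orbit $x_0=\mu_u^{-n}U(\xi_-,\xi)$ and $y_n=\mu_s^nV(\xi_-,\xi)$, where $U,V$ are bounded and $|\partial_\xi U|\asymp|\partial_{\xi_-}V|\asymp1$. In the coordinates $(\xi,\xi_-)$, the map $f^n\circ G$ is $(\xi,\xi_-)\mapsto(\xi_+,\xi)$, where
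$$
\Xi:=G_1\big(\xi,\mu_s^nV(\xi_-,\xi)\big)-\mu_u^{-n}U(\xi,\xi_+)=0 .
$$

As $n\to\infty$, $\Xi$ converges to $G_1(\xi,0)$. So there is $(\lambda^0_n,\xi_n)\to(0,x^*)$ such that $\Xi=\partial_\xi\Xi=0$ at $\lambda=\lambda_n^0$ and $\xi_-=\xi=\xi_+=\xi_n$. At this point put
$$
\sigma=-\partial_{\xi_+}\Xi,\qquad a=\tfrac12\partial_\xi^2\Xi,\qquad s=\partial_\lambda\Xi .
$$
Then $|\sigma|\asymp|\mu_u|^{-n}$ and $|a|\asymp|s|\asymp1$. Substitute
$$
\lambda=\lambda_n^0+\frac{\sigma^2c}{as},\qquad(\xi_-,\xi,\xi_+)=(\xi_n,\xi_n,\xi_n)+\frac\sigma a\,(Y,X,X_+).
$$
We have $\partial_{\xi_-}\Xi=O(|\mu_s|^n)=o(|\sigma|)$, and the second derivatives of $\Xi$ which involve $\xi_\pm$ tend to $0$. By Taylor's formula, $a\sigma^{-2}\Xi\to c+X^2-X_+$ uniformly on compact sets. Solving for $X_+$ gives $F_n\to Q$. It is injective in $Y$ because $f$ is injective. Finally $|\partial_YF_n|=|\partial_{\xi_-}\Xi/\partial_{\xi_+}\Xi|\asymp|\mu_u\mu_s|^n$, with the eigenvalues evaluated at $\lambda_n^0$.
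\end{proof}

\end{document}
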